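\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\swapnumbers
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newcommand{\para}[1]{\par\medskip\refstepcounter{lemma}\noindent\textbf{\thelemma\ #1}\ }
\newcommand{\head}[1]{\par\medskip\noindent\textbf{#1}\ }

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Path}{\operatorname{Path}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\hocolim}{\operatorname*{hocolim}}

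\title{Weak identity arrows in the stable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Simpson conjectured that higher groupoids with strict composition laws and
weak identity arrows model all homotopy types. We consider the general form
of the conjecture, in which whiskering is strict too, and ask whether it
holds at least for infinite loop spaces. It does not. The triple loop space
of the classifying space of such a groupoid is the zeroth space of a
spectrum on whose homotopy groups twice every class in the image of the
circle transfer acts as zero. So the conjecture fails at every prime, for
infinite loop spaces of arbitrarily high connectivity.

In the other direction, every stable type with three consecutive homotopy
groups has a model. Hence, for $N\geq 6$, these groupoids model all spaces
with homotopy in degrees $N,\dots,N+m$ if and only if $m\leq 2$.
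\end{abstract}

\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

\head{Weak units and homotopy types.}
Strict higher groupoids model few homotopy types: the simply connected ones
are products of Eilenberg--Mac\,Lane spaces \cite{BH,Ara}. Simpson
\cite{Simpson} traced the defect to the Eckmann--Hilton argument, and
conjectured that it disappears when the identity arrows alone are weakened.
Kock \cite{Kock} made the conjecture precise by means of fair categories, and
Joyal and Kock \cite{JK} proved it for simply connected $3$-types.

Henry \cite{Henry2} distinguished two globular forms of the conjecture. In
the \emph{regular} form only ball-shaped pasting diagrams can be composed.
He proved this form, and Chanavat and Hadzihasanovic \cite{CH} have since
obtained a related theorem with algebraic units. In the \emph{general} form
all the compositions of a strict $\omega$-category are kept, whiskering
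included, and he left it open. The models of Joyal and Kock are of this
second kind. So are the groupoids of the present paper, which we call
\emph{non-unital groupoids}.

\head{The stable question.}
The Eckmann--Hilton argument does its damage by giving pasting diagrams
symmetries. Henry \cite{Henry1} showed that without units there are none.
This makes infinite loop spaces the most promising case of the conjecture.
They have no Whitehead products, and they are assembled from free actions of
symmetric groups. In categorical language, the question is whether a Picard
$m$-groupoid can be semi-strictified after it has been delooped often enough.

We answer this question for every $m$. Weak units make room for the stable
classes $\eta$ and $\eta^2$. In the next stem there is an obstruction of a
new kind, which is linear in the homotopy groups and is unaffected by
delooping.

\head{Turning a circle.}
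Picture a weakly invertible cell as a wire. A closed wire, cut at a
cyclically ordered set $S$ of labelled points, falls into intervals. Adding
further cuts organises these configurations into a poset with the homology of
$\CP^\infty$.

Now start from a closed wire cut at a single point $o$. We can reach the
configuration $S$ by cutting at $S$ and then healing the cut at $o$. If
interchange is strict, the resulting cell does not depend on where $o$ lies
among the points of $S$. The whole poset therefore contracts. In the sphere
spectrum, on the other hand, this family of circles carries the classes of
the circle transfer. These classes must then act trivially, up to a factor
of~$2$.

\head{Scope.}
The homotopy type of a groupoid always means that of its classifying space.
The obstruction uses strict whiskering. It does not apply as it stands to
fair groupoids, where one can only compose with a weak identity, and we do
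not settle the stable question for those. Nor do we characterise all the
homotopy types that have a non-unital model.

\head{Sources of the methods.}
Moving cells past each other along auxiliary strands goes back to the train
tracks of \cite{JK}. Unexpected commutativity without units was observed in
\cite{Kock2}. Our partial monoids follow Segal \cite{Segal} and Schwede's
parsummable categories \cite{Schwede}. The relations between cutting and
healing are those of open string field theory, cf.~\cite{Costello}. The
calculations in Section~\ref{sec:transfer} use the cubes of Adams's cobar
construction \cite{Adams} and Connes's periodicity sequence \cite{Loday}.
The positive result rests on Henry's theorem \cite{Henry1}.

\subsection*{Organisation of the paper and overview of the results}

\head{\S\S 1--2 \ Groupoids and partial monoids.}
These sections contain the definitions and the homotopy theory we need.

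\head{\S 3 \ The spectrum of a groupoid.}
Whiskering lets us place cells on parallel sheets so that they commute. This
gives a spectrum $E$ whose zeroth space is the triple loop space of the
classifying space.

\head{\S\S 4--5 \ Cuts and the circle transfer.}
We carry out the argument sketched above, first in the groupoid and then in
the sphere spectrum.

\head{\S 6 \ The obstruction.}
The main result is the following.

\head{Theorem \ref{main}.}
\emph{Let $X$ be the classifying space of a non-unital groupoid. Then
$\Omega^3X\simeq\Omega^\infty E$ for a spectrum $E$ such that
$2\theta\cdot\pi_*E=0$ for every $\theta$ in the image of the circle
transfer. In particular $2\nu$, and $\alpha_1$ at every odd prime, act as
zero.}

\medskip\noindent
For instance, if $p$ is odd and $N\geq6$, the two-stage infinite loop space
with bottom group $\pi_N=\Z$ and $k$-invariant $P^1$ has no model.

\head{\S 7 \ Three homotopy groups.}
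We construct models for all stable $2$-types, and conclude:

\head{Theorem \ref{sharp}.}
\emph{Let $N\geq6$. Non-unital groupoids model all connected spaces with
homotopy in degrees $N,\dots,N+m$ if and only if $m\leq2$.}

\medskip\noindent
With strict units the corresponding bound is $m=0$.

\section{Non-unital groupoids}

\para{Strict $\omega$-categories.}
We identify a cell of a strict $\omega$-category $C$ with its iterated
identities. Its \emph{dimension} is the least $k$ for which it is a $k$-cell.
We write $x*_jy$ for composition along a $j$-cell, in diagrammatic order, and
$d_j^-$, $d_j^+$ for the $j$-source and $j$-target. For parallel
$(k-1)$-cells $u,v$, the $\omega$-category $C(u,v)$ has the $k$-cells
$u\to v$ as objects.

The classifying space $|C|$ is the diagonal of the multi-simplicial nerve; in
infinite dimension we take the union over the skeleta. It preserves finite
products. It is the classifying space of the simplicial category with the
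objects of $C$ and hom spaces $|C(x,y)|$. In particular there are natural
maps
\begin{equation}\label{path}
\Delta^1\times|C(x,y)|\longrightarrow|C|.
\end{equation}
By iteration, a map $|C|\to X$ induces a map from each $|C(u,v)|$ to an
iterated path space of $X$, which we denote by $\Path_X(u,v)$.

\para{Non-unital categories.}
A \emph{non-unital $\omega$-category} $G$ is a globular set with all the
compositions of a strict $\omega$-category, including those between cells of
different dimensions, subject to associativity and interchange
\cite{Henry1,Henry2}. Adjoining identities gives a strict $\omega$-category
$G^+$ with two properties: the source and target of a cell of dimension
$k\geq1$ have dimension $k-1$, and the dimension of a composite is the
maximum of the dimensions of its factors. The $k$-cells of $G$ are the cells
of dimension $k$ in $G^+$. The reader may take this as the definition.

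Each $G(u,v)$ is again non-unital, and $G^+(u,v)$ is $G(u,v)^+$ together with
an isolated identity object if $u=v$. We put $|G|=|G^+|$. An $n$-category is
regarded as an $\omega$-category by giving each $n$-cell one endo-cell in
each higher dimension.

\para{Groupoids.}\label{gpd}
Let $\pi_0G$ be the set of objects modulo the equivalence relation generated
by the $1$-cells. A functor is an \emph{equivalence} if it is bijective on
$\pi_0G$ and on every $\pi_0G(u,v)$. We call $G$ a \emph{non-unital groupoid}
if the following hold in all dimensions.
\begin{itemize}
\item[(i)] Two parallel cells in the same component are the source and target
of a cell. In particular every cell has an endo-cell.
\item[(ii)] For a $k$-cell $f:v\to v'$, composition with $f$ gives
equivalences $G(u,v)\to G(u,v')$ and $G(v',u)\to G(v,u)$.
\end{itemize}
These conditions express the existence of weak identities and weak inverses,
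cf.~\cite{Simpson,Kock}. They pass to the hom objects. We say that $G$
\emph{models} the homotopy type $|G|$.

\begin{lemma}\label{loops}
An equivalence of non-unital groupoids induces a homotopy equivalence of
classifying spaces. For objects $x,y$ of a non-unital groupoid $G$, the map
$|G(x,y)|\to\Path_{|G|}(x,y)$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
We show by induction on $m$ that equivalences induce homotopy equivalences on
$m$-truncations. This is clear for $m=0$. Assume it for $m$, and let
$\mathcal D$ be the $\infty$-category with the objects of $G$ and hom spaces
$\tau_{\leq m}|G^+(x,y)|$.

By (ii) and the induction hypothesis, the functor
$y\mapsto\tau_{\leq m}|G(x,y)|$ inverts all arrows of $\mathcal D$. It is
therefore the fibre functor of a fibration $Z\to B\mathcal D$, where $Z$ is
its homotopy colimit. Precomposition with an endo-cell of $x$ is a
self-equivalence of this functor, and it factors through the representable
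functor $\mathcal D(x,-)$. The latter has contractible homotopy colimit, so
$Z$ is contractible. Hence
$\tau_{\leq m}|G(x,y)|\simeq\Path_{B\mathcal D}(x,y)$.

The map $|G|\to B\mathcal D$ is the realisation of a simplicial map that is
bijective in degree $0$ and $(m+1)$-connected in the other degrees. So it is
$(m+2)$-connected. Thus $|G(x,y)|\to\Path_{|G|}(x,y)$ is an equivalence on
$m$-truncations. This gives the statement for $m+1$, and both assertions
follow.
\end{proof}

\begin{lemma}\label{whisker}
Let $G$ be a non-unital groupoid.
\begin{itemize}
\item[\rm(a)] Let $u,v$ be parallel $(k-1)$-cells and let $y$ be a cell of
dimension $l$, with $j<l\leq k$. If the operation $x\mapsto x*_jy$ is defined
on $G(u,v)$, it is an equivalence onto the corresponding hom object. The same
holds on the other side.
\item[\rm(b)] A full subcategory of $G$ that meets every component is a
non-unital groupoid, and its inclusion is an equivalence.
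\end{itemize}
\end{lemma}

\begin{proof}
If $l=j+1$, the operation in (a) is induced on hom objects by one of the
equivalences in \ref{gpd}(ii). If $l>j+1$, write
\[
x*_jy=(x*_jd^-_{j+1}y)*_{j+1}(d^+_{j+1}x*_jy).
\]
The last bracket does not depend on $x$, so we conclude by descending
induction on $j$. Part (b) follows from \ref{gpd}(i).
\end{proof}

\section{Partial monoids and spectra}

\para{Partial monoids.}
Fix a countably infinite set $\Omega$. A \emph{partial monoid} $M$ assigns a
simplicial set $M(S)$ to each finite $S\subset\Omega$, with $M(\emptyset)$ a
point. It has products $M(S)\times M(T)\to M(S\cup T)$ for disjoint $S$ and
$T$, which are strictly associative, commutative and unital. We call $S$ the
\emph{support} of the elements of $M(S)$. We also use partial monoids in
sets, categories and $\omega$-categories, and pass tacitly to classifying
spaces.

The formula
\[
M\langle n\rangle=\coprod_{S_1,\dots,S_n\text{ disjoint}}
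M(S_1)\times\dots\times M(S_n)
\]
defines a $\Gamma$-space. Let $K(M)$ be its spectrum \cite{Segal,BF}. The
functor $K$ preserves equivalences and geometric realisations. There are
natural maps $M(S)\to\Omega^\infty K(M)$, which take products to sums up to
natural homotopy.

Let $\one$ be the terminal partial monoid. We define $U(M)$ by the cofibre
sequence
\[
K(M)\xrightarrow{\ \partial\ }K(\one)\longrightarrow U(M).
\]
We write $\Sp$ for the sphere spectrum and $\Sp[Q]$ for $\Sigma^\infty Q_+$.

\begin{lemma}\label{free}
Let $M$ be a partial monoid in sets, in which every element is uniquely a
product of elements of a set $Q$ of indecomposables. Then
$\Sp[Q]\to K(M)$ is an equivalence. In particular
$K(\one)\simeq\Sp[\Omega]$.
\end{lemma}

\begin{proof}
The value of the $\Gamma$-space on $S^d$ consists of finite families of
indecomposables with disjoint supports, each placed at a point of $S^d$, and
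discarded at the base point. Filter by the size $j$ of the family. The
subquotients are wedges of copies of $S^{dj}$, and those with $j\geq2$
disappear stably.
\end{proof}

\para{Differences.}\label{diff}
Any two points of $M(S)$ have the same image in $\one$. So their difference in
$K(M)$ lifts canonically to the fibre of $\partial$. For a vertex $x'$ of
$M(S)$ this gives a map
\[
\tau:\Sp[M(S)]\longrightarrow\Sigma^{-1}U(M),\qquad x\longmapsto x-x'.
\]
It is natural in $M$ and $x'$, and equivariant for symmetries that permute
$\Omega$. Multiplying $x$ and $x'$ by the same element of disjoint support
leaves $\tau$ unchanged, up to natural homotopy.

\para{Arrows.}\label{arrows}
Let $M$ be a partial monoid in $\omega$-categories, and let $s,t:\one\to M$ be
two multiplicative families of objects. The hom categories $M(S)(s_S,t_S)$
form a partial monoid $M(s,t)$. The maps (\ref{path}) give a homotopy between
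$s\partial$ and $t\partial$, as maps $K(M(s,t))\to K(M)$. Hence $t-s$ extends
to a map
\begin{equation}\label{Umap}
U(M(s,t))\longrightarrow K(M).
\end{equation}
If $s=t$, the same homotopy is a loop, and defines a map
\begin{equation}\label{loopmap}
K(M(s,s))\longrightarrow\Sigma^{-1}K(M).
\end{equation}
On $|M(S)(s_S,s_S)|$, this last map is the natural map to the loop space of
$|M(S)|$, followed by the map to $\Omega^\infty K(M)$ and translation of the
loop to the origin.

\section{The spectrum of a groupoid}

From here until Section~\ref{sec:obstruction}, $G$ is a non-unital groupoid
and $X=|G|$. Fix an object as base point, an endo-cell $I$ of it, and
successive endo-cells $e^2:I\to I$, $e^3:e^2\to e^2$, and so on.

\para{Sheets.}
Let $I^m$ be the $m$-fold composite of $I$. We work in the colimit of the
$\omega$-categories $G^+(I^m,I^m)$ along $-*_0I$. The transition maps are
equivalences on the non-identity parts, so Lemmas~\ref{loops}
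and~\ref{whisker} apply in the colimit.

For a cell $x$ of $G(I,I)$ and $i\geq0$, let $x_i$ be the image of
$I^i*_0x$. We say that $x_i$ lies on \emph{sheet} $i$. By interchange,
\[
x_i*_1y_j=y_j*_1x_i\qquad(i\neq j).
\]
For a finite set $S$ of sheets, let $e^k_S$ be the $*_1$-product of the
$e^k_i$ with $i\in S$. For $N\geq3$ put
\[
\KK_N(S)=G^+(e^{N-1}_S,e^{N-1}_S).
\]
This is a strict monoidal $\omega$-category under $*_{N-1}$, and we write this
product by juxtaposition. Its objects are $N$-cells. For $S\subset S'$ there
are compatible strict monoidal functors
\[
\KK_N(S)\longrightarrow\KK_N(S'),\qquad
A\longmapsto A*_1e^{N-1}_{S'\setminus S}.
\]
We suppress them: every calculation takes place over the union of the sets of
sheets involved.

A \emph{simple} object on sheet $i$ is an object $x_i$, where
$x:e^{N-1}\to e^{N-1}$ is an $N$-cell of $G$. A \emph{split} object is a
non-empty product of simple objects. By Lemma~\ref{whisker}, the simple
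objects on any one sheet of $S$ meet every non-identity component of
$\KK_N(S)$. This remains true after multiplying them by a fixed split object.

\begin{lemma}\label{commute}
Every cell $A$ of $\KK_N(S)$ commutes with every simple object $x_j$ on a
sheet $j\notin S$. Both products equal $A*_1x_j$.
\end{lemma}

\begin{proof}
Over $S\cup\{j\}$ the two cells are $A*_1e^{N-1}_j$ and
$x_j*_1e^{N-1}_S=e^{N-1}_S*_1x_j$. Apply interchange between $*_1$ and
$*_{N-1}$.
\end{proof}

\para{Two partial monoids.}\label{nets}
Let $\Omega$ be the set of sheets other than $0$. For non-empty
$S\subset\Omega$, let $\NN_N(S)\subset\KK_N(S)$ be the full subcategory on the
split objects. Let $\NN^0_N(S)\subset\KK_N(S\cup\{0\})$ be the full
subcategory on the images of the same objects. Thus the higher cells of
$\NN^0_N(S)$ may use sheet $0$, but its objects do not.

Both $\NN_N$ and $\NN^0_N$ are partial monoids under the product of $\KK_N$.
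Only commutativity needs checking. Write a semicolon for composition along an
object. Let $A$ run from the object $a$ to $a'$, let $B$ run from $b$ to
$b'$, and suppose the supports are disjoint. By Lemma~\ref{commute},
\[
AB=(Ab);(a'B)=(bA);(Ba')=BA.
\]

By Lemmas~\ref{loops} and~\ref{whisker}, $|\NN_N(S)|\simeq\Omega^NX$ for
non-empty $S$, and $\NN_N\to\NN^0_N$ is an equivalence in each support. Hence
$K(\NN_N)\simeq K(\NN^0_N)$.

\begin{prop}\label{spectrum}
There is a connective spectrum $E$ with $\Omega^\infty E\simeq\Omega^3X$, and
for each $N\geq3$ there is a map $K(\NN^0_N)\to\Sigma^{3-N}E$ such that
\[
|\NN^0_N(S)|\longrightarrow\Omega^{\infty+N-3}E
\]
is a homotopy equivalence for every non-empty $S$.
\end{prop}

\begin{proof}
It suffices to treat $\NN_N$. Let $\NN^+(S)\subset\KK_3(S)$ consist of the
split objects, the cells between them, and the identity object. It is
functorial for inclusions of $S$. The products of \ref{nets} make
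\[
\YY\langle n\rangle=\hocolim_{S_1,\dots,S_n\text{ disjoint}}\
|\NN^+(S_1)|\times\dots\times|\NN^+(S_n)|
\]
into a $\Gamma$-space. Let $E$ be its spectrum.

The space $\YY\langle n\rangle$ is a sum over the subsets
$J\subset\{1,\dots,n\}$, according to which coordinates are not the identity.
The summand for $J$ is the homotopy colimit of a diagram of equivalences,
indexed by the tuples with $S_i\neq\emptyset$ for $i\in J$. This poset is
contractible. Indeed, given finitely many tuples, choose distinct sheets
$l_i$ which they do not use, and consider the zigzag
$(S_i)\leq(S_i\cup\{l_i\})\geq(\{l_i\})$.

So $\YY$ is special, and $\YY\langle1\rangle\simeq *\amalg Y$ with
$Y\simeq|\NN_3(S)|\simeq\Omega^3X$. Multiplication by any point of $Y$ is a
self-equivalence of $Y$, by Lemmas~\ref{commute} and~\ref{whisker}. The group
completion theorem \cite{MS} then shows that $Y\to\Omega^\infty E$ is a
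homology equivalence. The components of both spaces are simple, so it is a
homotopy equivalence. The inclusion of the vertices in the homotopy colimit
gives the required map $K(\NN_3)\to E$.

For the inductive step, the objects $e^N_S$ form a multiplicative family $e$
in $\NN_N$. Let $A$ and $B$ be cells of $\NN_N(e,e)$ with disjoint supports
$S$ and $T$. By interchange and Lemma~\ref{commute}, their product is
\[
(A\,e^N_T)*_N(e^N_S\,B)=(A*_1e^N_T)*_N(B*_1e^N_S).
\]
This is their product in $\KK_{N+1}$. So $\NN_{N+1}$ is a partial submonoid
of $\NN_N(e,e)$. Now use (\ref{loopmap}), together with Lemmas~\ref{loops}
and~\ref{whisker}(b).
\end{proof}

\section{Cutting a wire}

\para{The poset of cuts.}\label{cuts}
Identify $\Omega$ with the set of symbols $k^-$ and $k^+$, where $k$ runs over
an infinite set $L$ of \emph{labels}. Fix a label $q$. Introduce symbols
\[
y_{ij}\ \text{ with support }\{i^-,j^+\},\qquad
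h_k\ \text{ with support }\{k^-,k^+\},
\]
for all $i,j,k\in L$. Think of $y_{ij}$ as an interval with ends $i$ and $j$,
and of $h_k$ as a cut that has not yet been made.

Let $\CC$ be the following partial monoid in posets. Its elements are the
finite sets of symbols with disjoint supports, written as products. The order
is generated by the products of the \emph{cuts}
\begin{equation}\label{cut}
y_{ij}\,h_{k_1}\cdots h_{k_m}\ \leq\ y_{ik_1}\,y_{k_1k_2}\cdots y_{k_mj}.
\end{equation}
The cut (\ref{cut}) is described by the \emph{word} $(i,k_1,\dots,k_m,j)$,
where $m\geq0$. Its letters are distinct, except that the first may equal the
last. Each relation in $\CC$ is uniquely a product of cuts and of identities
of symbols $h_k$: the words are recovered by following the intervals of the
larger element.

For a finite non-empty $A\subset L$, let $\Lambda_A$ be the poset of
non-empty subsets of $A$ equipped with a cyclic order. It embeds in $\CC$ by
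sending a subset $S$ with successor function $\sigma$ to
\[
T_S=\prod_{i\in S}y_{i,\sigma i}\prod_{k\in A\setminus S}h_k.
\]
All these elements have the same support as $\prod_{k\in A}h_k$. Taking
differences with the latter, as in \ref{diff}, gives
\[
\tau_A:\Sp[\Lambda_A]\longrightarrow\Sigma^{-1}U(\CC).
\]
If $A\subset A'$, then $\tau_{A'}$ restricts to $\tau_A$ up to homotopy. This
holds equivariantly for any group of permutations of $L$ preserving $A$
and~$A'$.

\begin{prop}\label{strict}
Let $N\geq3$ and $z\in\pi_{N-3}E$. There is a map
$\zeta:U(\CC)\to\Sigma^{3-N}E$ which sends the generator $q^-$ to $z$, and
such that, for every $A$, the map $\zeta\tau_A$ is homotopic to a constant
on $|\Lambda_A|$.
\end{prop}

The proof occupies the rest of the section. We work in $\KK_N$, and the words
object, $1$-cell and $2$-cell refer to that category.

\para{The wire and its ends.}
Choose a simple object $w$ on sheet $0$, simple objects $s_a,t_a$ on each
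sheet $a\in\Omega$, and $1$-cells
\[
b_k:s_{k^-}\longrightarrow t_{k^-}w\ \text{ over }\{0,k^-\},\qquad
a_k:s_{k^+}w\longrightarrow t_{k^+}\ \text{ over }\{0,k^+\}.
\]
We first choose $s_{q^-}$ and $t_{q^-}$ so that their classes in
$\pi_{N-3}E$ differ by $z$. We then choose $w$ so that $b_q$ exists, and
finally the remaining objects so that the other $1$-cells exist. All this is
possible by Proposition~\ref{spectrum} and \ref{gpd}(i), because simple
objects meet every component. The products $s_S$ and $t_S$ are multiplicative
families in $\NN^0_N$.

\para{Composition along the wire.}
A \emph{wire cell} of type $\omega\to\omega'$, with support
$S\subset\Omega$, is a $1$-cell or $2$-cell over $S\cup\{0\}$ running from the
object $s_S\omega$ to the object $t_S\omega'$. Here each of $\omega,\omega'$
is either $w$ or the unit $1$. For wire cells $P:\omega\to\omega'$ and
$P':\omega'\to\omega''$ with disjoint supports $S$ and $S'$, put
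\[
P\diamond P'=(P\,s_{S'});(t_S\,P').
\]
This makes sense by Lemma~\ref{commute}. The operation is strictly
associative, and satisfies interchange with the vertical composition of
$2$-cells.

A wire cell $Y$ of type $1\to1$ is called a \emph{scalar}. Suppose its
support is disjoint from that of $P:\omega\to\omega'$. Expanding $YP$ by
interchange in the two possible ways, and using Lemma~\ref{commute}, gives
\begin{equation}\label{scalar}
(Y\omega)\diamond P=YP=P\diamond(Y\omega').
\end{equation}
So scalars can be moved freely through a $\diamond$-product. On scalars
themselves, $\diamond$ is the commutative product of $\NN^0_N(s,t)$.

\para{Cutting and healing.}
The cell $a_k\diamond b_k$ has type $w\to w$. Multiplication by $w$ is an
equivalence on hom objects. So there is a scalar $1$-cell $h_k$, with support
$\{k^-,k^+\}$, for which there are $2$-cells
\[
c_k:h_kw\Longrightarrow a_k\diamond b_k,\qquad
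g_k:a_k\diamond b_k\Longrightarrow h_kw.
\]
We impose no relation between them. Define scalars
\begin{align*}
y_{ij}&=b_i\diamond a_j,\\
\delta(i,k_1,\dots,k_m,j)&=b_i\diamond c_{k_1}\diamond\dots\diamond
c_{k_m}\diamond a_j.
\end{align*}
By (\ref{scalar}), the source and target of this $2$-cell are the two sides
of (\ref{cut}). By interchange, applying some of the $c_{k_r}$ first and the
others afterwards gives the same $2$-cell. We have therefore defined a map of
partial monoids
\[
\Phi:\CC\longrightarrow\NN^0_N(s,t).
\]
Let $\zeta$ be the composite of $U(\Phi)$, the map (\ref{Umap}), and the map
of Proposition~\ref{spectrum}. It sends $q^-$ to $z$.

\para{The position of the healed cut is forgotten.}
Fix $A$ and a label $o\notin A$. Put
\[
\mu(i,j)=b_i\diamond g_o\diamond a_j:\ y_{io}\,y_{oj}\Longrightarrow
h_o\,y_{ij}.
\]
From now on we omit identity factors, and write $\circ$ for vertical
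composition of $2$-cells, from right to left. Expand each of
\[
b_i\diamond g_o\diamond c_k\diamond a_j\qquad\text{and}\qquad
b_i\diamond c_k\diamond g_o\diamond a_j
\]
by interchange in both orders. If $g_o$ is applied first, the two results
agree by (\ref{scalar}). Hence
\begin{equation}\label{frob}
\mu(i,k)\circ\delta(o,k,j)=\delta(i,k,j)\circ\mu(i,j)
=\mu(k,j)\circ\delta(i,k,o).
\end{equation}
The case $i=j$ is allowed.

For distinct $k_1,\dots,k_m\in A$ with $m\geq1$, define
\[
\gamma(k_1,\dots,k_m)=\mu(k_m,k_1)\circ\delta(o,k_1,\dots,k_m,o).
\]
This is a $2$-cell $y_{oo}\prod_{k\in A}h_k\Rightarrow h_oT_S$, where
$S=\{k_1,\dots,k_m\}$ has the evident cyclic order. It is defined because the
factors $y_{k_mo}$ and $y_{ok_1}$ can be brought together, scalars being
strictly commutative. For another label $k\in A$, equation (\ref{frob}) gives
\[
\gamma(k,k_1,\dots,k_m)=\delta(k_m,k,k_1)\circ\gamma(k_1,\dots,k_m)
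=\gamma(k_1,\dots,k_m,k).
\]
So $\gamma$ depends only on the cyclic order. After a rotation, any insertion
of a new label takes place between $k_m$ and $k_1$. The same equation
therefore shows that $\gamma$ is a natural transformation from a constant
functor to the restriction of $\Phi$ along
$\Lambda_A\subset\Lambda_{A\cup\{o\}}\subset\CC$.

That restriction is thus null-homotopic. By naturality of differences,
$\zeta\tau_A$ factors through it. This proves Proposition~\ref{strict}.
\qed

\section{The circle transfer}\label{sec:transfer}

This section makes no reference to $G$.

\begin{lemma}\label{words}
Let $W$ be the semi-simplicial set whose vertices are the labels, whose other
simplices are the words of \ref{cuts}, and whose faces omit letters. Then $W$
has the homology of a point.
\end{lemma}

\begin{proof}
Clearly $W$ is connected. Given a cycle of positive degree, choose a letter
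$l$ that it does not use, and put
$H(k_0,\dots,k_r)=(k_0,l,k_1,\dots,k_r)$. For a word $v=(k_0,\dots,k_r)$ with
$r\geq1$,
\[
(dH+Hd)v=(l,k_1,\dots,k_r)+(k_1,l,k_2,\dots,k_r)-v.
\]
So the cycle is homologous to one whose words have no repeated letter. Such a
cycle bounds, by prefixing another new letter.
\end{proof}

\begin{prop}\label{sphere}
The generator $q^-$ defines an equivalence $\Sp\to U(\CC)$. It is equivariant
for the permutations of $L$ fixing $q$, acting trivially on $\Sp$.
\end{prop}

\begin{proof}
In each degree, the nerve of $\CC$ satisfies the hypothesis of
Lemma~\ref{free}. So the homology of $K(\CC)$ is the homotopy of the
simplicial abelian group spanned by the indecomposable simplices. Here a face
operator sends an indecomposable to the sum of the factors of its face. The
constant simplices $h_k$ span a constant subgroup. Let $D$ be the quotient.

A word with $m$ inner letters determines a cube $(\Delta^1)^m\to\CC$, whose
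vertices record which inner letters have been cut. The remaining
indecomposables are exactly the simplices of these cubes along which every
coordinate passes from $0$ to $1$. Filtering $D$ by $m$, we find that each
word contributes one class, in degree $m$.

Consider the faces of the cube of $(i,k_1,\dots,k_m,j)$, modulo the $h_k$. On
the face where $k_r$ is never cut, we get the cube of the word with $k_r$
omitted. On the face where $k_r$ is cut from the start, we get the sum of the
cubes of $(i,\dots,k_r)$ and $(k_r,\dots,j)$, composed with projections. Such
a summand has $m-1$ inner letters only if it is $(k_1,\dots,j)$ or
$(i,\dots,k_m)$. With the usual signs for a cube, the differential is
therefore that of $W$, up to an overall sign.

By Lemma~\ref{words}, $D$ has no homology in positive degrees. In degree $0$
we get the $1$-chains of $W$ modulo boundaries, which are free on the
$y_{qk}$ with $k\neq q$. Thus $H_*K(\CC)$ is concentrated in degree $0$, with
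basis these $y_{qk}$ and all the $h_k$. Their images under $\partial$ are
$q^-+k^+$ and $k^-+k^+$. Together with $q^-$ these form a basis of
$\Z[\Omega]$. So $q^-$ is a homology equivalence of connective spectra. The
equivariance is clear.
\end{proof}

We now identify $U(\CC)$ with $\Sp$. For an infinite set $L'$ of labels, let
$\Lambda_{L'}$ be the union of the $\Lambda_A$ with $A\subset L'$.

\begin{lemma}\label{connes}
The space $|\Lambda_{L'}|$ has the homology of $\CP^\infty$. An inclusion of
infinite sets of labels induces an isomorphism in homology.
\end{lemma}

\begin{proof}
The poset $\Lambda_{L'}$ is the face poset of a cell complex with an
$r$-simplex for each cyclic order on $r+1$ labels. Let $C_r$ be free on the
sequences of $r+1$ distinct labels. Let $b$ be the alternating sum of all
omissions of a letter, and $b'$ the same sum without its last term. Let
$\rho$ be $(-1)^r$ times the rotation. The cellular chain complex is
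$C^\lambda=C/(1-\rho)$. As rotation acts freely, the standard sequence of
complexes \cite[\S2.1]{Loday}
\[
0\longrightarrow C^\lambda\xrightarrow{\ \text{norm}\ }(C,b')
\xrightarrow{\ 1-\rho\ }(C,b)\longrightarrow C^\lambda\longrightarrow0
\]
is exact. Prefixing a new label shows that $(C,b')$ is acyclic and that
$(C,b)$ has the homology of a point. Hence $H_0C^\lambda=\Z$,
$H_1C^\lambda=0$ and $H_rC^\lambda\cong H_{r-2}C^\lambda$ for $r\geq2$,
naturally in $L'$.
\end{proof}

\para{Transfer classes.}
Let $V$ be the tautological complex line bundle on $BS^1$. For a space $B$
over $BS^1$, let $\Th(B)$ be the Thom spectrum of the virtual bundle
$\mathbb R^2-V$. The inclusion of the bottom cell of $\Th(BS^1)$ sits in a
cofibre sequence
\[
\Sigma\,\Sp[\CP^\infty]\longrightarrow\Sp\longrightarrow\Th(BS^1),
\]
whose first map is the circle transfer, cf.~\cite{MT}. A \emph{transfer
class} is an element of $\pi_*\Sp$ in the image of this map. Equivalently, it
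is an element that vanishes in $\Th(BS^1)$, and this is the only description
we use.

The generator $\nu$ of $\pi_3\Sp=\Z/24$ is a transfer class, and so is
$\alpha_1\in\pi_{2p-3}\Sp$ for each odd prime $p$. We recall why. The
spectrum $\Th(BS^1)$ has one cell in each even dimension $\geq0$, and its
Thom class is not killed by $Sq^2$, $Sq^4$ or $P^1$. At an odd prime, the
cell of dimension $2p-2$ is therefore attached by a unit multiple of
$\alpha_1$. At $2$, the $2$-skeleton is the cone on $\eta$, its third homotopy
group is generated by $\nu$, and the $4$-cell is attached by an odd multiple
of~$\nu$.

\begin{prop}\label{transfer}
Let $\theta\in\pi_r\Sp$ be a transfer class. For some finite $A$, the class
$2\theta$ is the image under $\tau_A$ of an element in the kernel of
$\pi_{r-1}\Sp[\Lambda_A]\to\pi_{r-1}\Sp$.
\end{prop}

\begin{proof}
Choose an infinite $L'\subset L$ which contains $q$ and has infinite
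complement, and exhaust it by a sequence of finite sets $A$. Restrict each
$\tau_A$ to the fibre of $\Sp[\Lambda_A]\to\Sp$ and pass to the telescope.
This gives a map $\Sigma\,\Sigma^\infty|\Lambda_{L'}|\to\Sp$. Let
$\iota:\Sp\to R$ be its cofibre. We must show that $2\iota\theta=0$.

By Lemma~\ref{connes}, the homotopy groups of $R$ are finitely generated. For
finite $A\subset L'$, the map $\iota\tau_A$ is constant on $|\Lambda_A|$, with
value in the image of $\pi_1\Sp=\Z/2$. Hence
\begin{equation}\label{kill}
2\iota\tau_A=0.
\end{equation}

\emph{Step 1: a cyclic symmetry.}
Let $n\geq2$. Take $n$ labels outside $L'$, denoted $A_1=\{1,\dots,n\}$. Let
the cyclic group $C_n$ permute them cyclically and fix all other labels. The
element $T=y_{12}y_{23}\cdots y_{n1}$ of $\Lambda_{A_1}$ is fixed. By
Proposition~\ref{sphere}, evaluating $\tau_{A_1}$ at $T$ defines a stable
cohomotopy class $\tau(T):\Sp[BC_n]\to\Sigma^{-1}\Sp$. We claim that
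$2\iota\tau(T)$ vanishes on every finite subcomplex $B\subset BC_n$.

By Lemma~\ref{connes}, the map
\[
|\Lambda_{L'}|\times BC_n\longrightarrow|\Lambda_{A_1\cup L'}|_{hC_n}
\]
is a stable equivalence. Since $B$ is finite, there is a finite
$A\subset L'$ such that the map $B\to|\Lambda_{A_1\cup A}|_{hC_n}$ given by
$T$ factors stably through $|\Lambda_A|\times BC_n$. On that product, the
class defined by $\tau_{A_1\cup A}$ is pulled back from $\tau_A$. Indeed, it
can be computed using only the labels in $L'$, which $C_n$ fixes. The claim
now follows from (\ref{kill}).

\emph{Step 2: a Thom class.}
Let $F\subset\CC$ be the discrete partial monoid generated by the $h_i$ and
the $y_{i,i+1}$, for $i\in\Z/n$. We regard it as a partial monoid on the $2n$
symbols $i^\pm$. The class $\tau(T)$ factors equivariantly as
\[
S^1\xrightarrow{\ f\ }U(F)\xrightarrow{\ \epsilon\ }U(\CC)\simeq\Sp.
\]
By Lemma~\ref{free}, $U(F)$ has free $C_n$-cells: a $0$-cell for each $i^\pm$,
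and a $1$-cell for each $h_i$ and $y_{i,i+1}$. The attaching map is
determined up to equivariant homotopy by its effect on $\pi_0$. After changing
the sign of the cells $i^+$, we obtain $U(F)\simeq\Sp[Z]$, where $Z$ is a
$2n$-gon rotated by $C_n$. Thus $Z$ is the unit circle in $V$. The homology
class of $f$ is $\sum y_{i,i+1}-\sum h_i$, which is the fundamental class of
$Z$ up to sign.

The map $\epsilon$ is an element of the stable cohomotopy ring
$\pi^0(Z/C_n)=\Z\oplus\Z/2$. It takes the value $1$ on the vertex $1^-$, so it
is a unit. Multiplication by it is an equivariant automorphism of $\Sp[Z]$.
We may therefore assume that $\epsilon$ is the first map in the cofibre
sequence
\[
\Sp[Z]\longrightarrow\Sp\longrightarrow S^V.
\]
Smash this sequence with $R$, and view it as a sequence of local systems on a
finite connected subcomplex $B\subset BC_n$. By Step~1, the map
$2\iota\wedge f$ lifts over $B$ to a map $S^1\to\Sigma^{-1}R\wedge S^V$. This
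is the same as a map $\Th(B)\to R$. Both $f$ and the boundary map
$\Sigma^{-1}S^V\to\Sp[Z]$ have degree $\pm1$ on the top cell of $Z$. So our map
restricts to $\pm2\iota$ on the bottom cell of $\Th(B)$.

\emph{Step 3: passage to the circle.}
Let $C_\infty\subset S^1$ be the union of the $C_n$. The map
$BC_\infty\to BS^1$ is an equivalence in homology with any finite
coefficients. So the cofibre of $\Th(BC_\infty)\to\Th(BS^1)$ is a rational
spectrum. As $\theta$ vanishes in $\Th(BS^1)$, its image in
$\pi_r\Th(BC_\infty)$ is divisible by every positive integer $d$. For a given
$d$, this divisibility already holds in $\Th(B)$, for some $n$ and some finite
connected $B\subset BC_n$. By Step~2, $2\iota\theta$ is divisible by $d$ in
$\pi_rR$. That group is finitely generated, so $2\iota\theta=0$.
\end{proof}

\section{The obstruction}\label{sec:obstruction}

\begin{theorem}\label{main}
Let $X$ be the classifying space of a non-unital groupoid, with any base
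point. Then $\Omega^3X\simeq\Omega^\infty E$ for a spectrum $E$ such that
$2\theta\cdot\pi_*E=0$ for every transfer class $\theta$. In particular
$2\nu$, and $\alpha_1$ at every odd prime, act as zero.
\end{theorem}

\begin{proof}
Take $E$ from Proposition~\ref{spectrum}. Let $z\in\pi_{N-3}E$, and take
$\zeta$ from Proposition~\ref{strict}. Under the identification of
Proposition~\ref{sphere}, $\zeta$ is the map $z$. By
Proposition~\ref{transfer}, $2\theta=\tau_A\xi$ for some $\xi$ that vanishes
in $\pi_*\Sp$. Since $\zeta\tau_A$ is constant on $|\Lambda_A|$, it factors
through $\Sp[\Lambda_A]\to\Sp$. Hence $2\theta\cdot z=\zeta\tau_A\xi=0$.
\end{proof}

\begin{cor}\label{examples}
The following infinite loop spaces are not modelled by non-unital groupoids.
\begin{itemize}
\item[\rm(a)] For $p$ odd and $N\geq6$, the fibre of
$P^1:K(\Z,N)\to K(\Z/p,N+2p-2)$, and its $p$-localisation.
\item[\rm(b)] For $N\geq7$, the $(N+3)$-type of $S^N$, and its
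$2$-localisation.
\end{itemize}
\end{cor}

\begin{proof}
Let $x\in\pi_NX$, and let $\beta:S^{N-3+r}\to S^{N-3}$ stabilise to a transfer
class. Under $\pi_*X\cong\pi_{*-3}E$, the composite $x\circ\Sigma^3\beta$
corresponds to the product of $x$ with that class. So it is killed by $2$
whenever $X$ has a model. Now $\alpha_1$ is defined on $S^3$ and $\nu$ on
$S^4$. In (a) the bottom class supports $\alpha_1$, and in (b) it
supports~$2\nu$.
\end{proof}

\section{Three homotopy groups}

\begin{prop}\label{positive}
Let $E$ be a spectrum with homotopy in degrees $0,1,2$, and let $N\geq1$. Then
$X=\Omega^\infty\Sigma^NE$ is modelled by a non-unital groupoid.
\end{prop}

We first present the objects and arrows of $\Omega^\infty E$ by string
diagrams, then place these diagrams in dimensions $N$ and $N+1$, and finally
add the top cells.

\para{String diagrams.}
Take a set of colours and a set of operations, each operation having a
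non-empty list of coloured inputs and a non-empty list of coloured outputs.
Let $\FF$ be the free symmetric monoidal category on these data. Its objects
are finite coloured sets. Its arrows are isomorphism classes of directed
acyclic graphs whose vertices are labelled by operations. Write $K(\FF)$ for
its spectrum \cite{Segal}. The next lemma is a form of the fact that $\FF$ is
also free in the homotopy coherent sense, cf.~\cite{BS}.

\begin{lemma}\label{graphs}
The spectrum $K(\FF)$ is obtained from a wedge of spheres, one for each
colour, by attaching a $1$-cell for each operation along the difference of
its outputs and inputs.
\end{lemma}

\begin{proof}
The colours and operations define a map from this cell spectrum to $K(\FF)$.
We compute the target from the simplicial groupoid of chains of arrows in
$\FF$. A graph has no non-trivial automorphism fixing its inputs and outputs,
because every vertex can be reached from an input. So a chain of $n$ arrows is
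a graph with a weakly increasing function from its vertices to
$\{1,\dots,n\}$. These form the free symmetric monoidal groupoid on the
connected chains. By the Barratt--Priddy--Quillen theorem \cite{Segal}, its
spectrum is the suspension spectrum of the groupoid of connected chains.

Filter by the number of vertices. A single edge contributes the sphere of its
colour. Any other connected graph contributes the homotopy orbits of $O/O'$
under its automorphism group. Here $O$ is the polytope of weakly increasing
functions from the vertices to $[0,1]$, and $O'$ consists of those that take
the value $0$ or $1$. With one vertex this is the $1$-cell of an operation.

With more vertices, $O'$ is contractible. Indeed, the functions taking the
value $0$ form a star-shaped set, as do those taking the value $1$. The
intersection of these sets is the space of non-constant weakly increasing real
functions, modulo translation and positive scaling. As the graph is
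connected, such functions form a non-empty convex set. So these graphs
contribute nothing.
\end{proof}

Take as colours one point in each component of $\Omega^\infty E$. Take one
operation for each pair of non-empty lists of colours and each homotopy class
of paths between their sums. The lemma gives a map $K(\FF)\to E$ realising
these points and paths.

\para{Occurrences.}
A polygraph $P$ is \emph{positive} if the source and target of each
$k$-dimensional generator have dimension $k-1$. The free $\omega$-category
$P^*$ is then of the form $G^+$. Henry \cite{Henry1} proves that every cell
$u$ of $P^*$ is the image of the universal cell of a \emph{polyplex}
$\underline u\to P$, which is unique up to unique isomorphism. The polyplex of
$u*_jv$ is the pushout of $\underline u$ and $\underline v$ along the
polyplex of their common $j$-boundary.

If $P$ has dimension $N$, let $T(u)$ be the set of $N$-dimensional generators
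of $\underline u$. It is empty exactly when $u$ has dimension less than $N$.
For $j<N$ we have canonical bijections $T(u*_jv)\cong T(u)\amalg T(v)$. By
uniqueness, they are compatible with associativity and interchange.

Let $P$ have one object. For $1\leq k<N$, give it one $k$-dimensional
generator for each parallel pair of cells of dimension $k-1$. For $k=N$, give
it one for each such pair and each colour. Each $T(u)$ is then an object of
$\FF$.

Extend $P^*$ to a strict $(N+1)$-category $D$. The cells of dimension $N+1$,
between parallel cells $u,v$ of dimension $N$, are the graphs $T(u)\to T(v)$
with at least one vertex. Composition along $N$-cells is composition in
$\FF$, and all lower compositions are disjoint union.

The assignment $T$ is a pseudonatural map from the $N$-fold nerve of $D$ to
the $N$-fold bar construction on $\FF$. It therefore gives
\[
\phi:|D|\longrightarrow\Omega^\infty\Sigma^NK(\FF)\longrightarrow X.
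\]
Cells of dimension less than $N$ go to the base point. On the hom category
between two $(N-1)$-cells, $\phi$ is $T$ followed by
$|\FF|\to\Omega^\infty E$. By our choice of generators we have:
\begin{itemize}
\item[($*$)] For $1\leq k\leq N+1$ and parallel cells $u,v$ of dimension
$k-1$, every component of $\Path_X(u,v)$ contains the image of a cell of
dimension $k$.
\end{itemize}

\para{The top cells.}
Put $n=N+2$. We use a construction in the spirit of flagged higher categories
\cite{AF}. Let $\Theta_n$ be the category of globular pasting shapes of
dimension at most $n$. Strict $n$-categories are the set-valued presheaves on
$\Theta_n$ that satisfy the Segal condition \cite{Berger}. For a shape
$\vartheta$ with $(n-1)$-skeleton $\vartheta'$, form the homotopy pullback
\[
\widehat D(\vartheta)=\Hom(\vartheta',D)\times_{\Map(|\vartheta'|,X)}X,
\]
using $\phi$ on the left and constant maps on the right.

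By induction on $n$, the space $|\vartheta'|$ is the geometric realisation of
the globular set generating $\vartheta'$, and is a wedge of $(n-1)$-spheres.
So $\widehat D$ satisfies the Segal condition. It is discrete because $X$ is
an $n$-type. Thus $\widehat D$ is a strict $n$-category extending $D$, whose
$n$-cells $u\to v$ are the points of the discrete space $\Path_X(u,v)$. The
projections to $X$ extend $\phi$ to $|\widehat D|$.

Define a non-unital $\omega$-category $G$ as follows. For $k<n$, its
$k$-cells are the cells of dimension $k$ in $D$. For $k\geq n$, they are all
the $k$-cells of $\widehat D$ whose $(n-1)$-source and target are cells of
$G$. There is a functor $G^+\to\widehat D$, and hence a map $|G|\to X$.

We claim that $|G(u,v)|\to\Path_X(u,v)$ is always an equivalence. If $u$ and
$v$ have dimension at least $n-1$, each component of $G(u,v)$ has one cell in
each dimension. It is contractible by Lemma~\ref{loops}, so the claim holds.

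Now use descending induction. The space $|G(u,v)|$ is the realisation of the
semi-simplicial space of chains of cells. By the induction hypothesis, this is
the \v Cech nerve of the map from the set of objects of $G(u,v)$ to
$\Path_X(u,v)$. That map meets every component by ($*$), so its \v Cech nerve
realises to $\Path_X(u,v)$, cf.~\cite{ERW}. The same argument gives
$|G|\simeq X$.

Conditions \ref{gpd}(i) and (ii) follow from the corresponding properties of
path spaces. This proves Proposition~\ref{positive}.
\qed

\begin{theorem}\label{sharp}
Let $N\geq6$. Non-unital groupoids model all connected spaces with homotopy in
degrees $N,\dots,N+m$ if and only if $m\leq2$.
\end{theorem}

\begin{proof}
If $m\leq2$, such a space is $\Omega^\infty\Sigma^NE$ for a spectrum $E$ with
homotopy in degrees $0,1,2$, by the Freudenthal suspension theorem. So
Proposition~\ref{positive} applies. If $m\geq3$, take $p=3$ in
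Corollary~\ref{examples}(a).
\end{proof}

\end{document}
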